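# Cutoff for riffle shuffles of decks with repeated cards

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every multiset of cards, we determine to within a bounded number of shuffles the total variation mixing time of the Gilbert–Shannon–Reeds riffle shuffle. There is always a cutoff. For $n$ cards divided equally among $h$ types, it occurs at $\log_2 n+\frac12\log_2 h$. This interpolates between $\log_2 n$ for a red–black deck and the Bayer–Diaconis value $\frac32\log_2 n$. We also find the distance inside the cutoff window from every starting order. When $h\to\infty$, it is a Gaussian profile governed by a weighted inversion number. When $h$ is fixed, it is the distance between two explicit Gaussian fields.

## 1. Introduction

A *deck* is a word $D=D_1\cdots D_n$ with $n_u$ cards of type $u$, where $n_1\ge\dots\ge n_h\ge1$ and $h\ge2$. Cards of the same type are indistinguishable. A permutation $\pi$ moves the card in position $i$ to position $\pi(i)$. Bayer and Diaconis [3] proved that $k$ riffle shuffles have law $Q_{2^k}$, where the *$a$-shuffle* $Q_a$ is
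$$Q_a(\pi)=a^{-n}\binom{n+a-1-\operatorname{des}\pi}{n}.\tag{1}$$
Let $d_D(a)$ be the total variation distance between the $a$-shuffled deck and a uniform rearrangement of $D$. For given multiplicities, put
$$d(a)=\max_D d_D(a),\qquad t_{\rm mix}(\varepsilon)=\min\{k:d(2^k)\le\varepsilon\}.$$

### Previous results

For distinct cards, $t_{\rm mix}=\frac32\log_2n+O(1)$, with a Gaussian profile [3]. Cutoff has since been extended to other ways of cutting a deck of distinct cards [11, 12].

Conger and Viswanath [5, 7] raised the problem for repeated cards. It motivated their normal approximations for descents and inversions of multiset permutations [6]. They proved that computing the transition probabilities is #P-complete, and estimated $d_D$ numerically for several games.

Assaf, Diaconis and Soundararajan [2] found the *separation* distance from the *sorted* deck. They also treated total variation for a single marked card, following Reyes and Conger–Viswanath. Conger and Howald [4] found the coefficient of $1/a$ in $d_D(a)$ when the deck is fixed and $a\to\infty$.

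To my knowledge, the total variation mixing time was known essentially only for distinct cards and for one marked card. Even for a red–black deck, the best upper bound I know of that holds for all starting orders is the Bayer–Diaconis bound. For random transpositions, in contrast, the cutoff profile with repeated cards is known [13].

### New results

The letters $C,c$ denote positive absolute constants unless stated otherwise. Define
$$H=\sum_{u=2}^h\frac{n_u}{n_{u-1}},\qquad h_*=H+\sqrt h .$$

**Theorem 1 (cutoff for every multiset).** We have $d(a)\le Cn\sqrt{h_*}/a$. For every $\varepsilon\in(0,1)$ there is a constant $C_\varepsilon$, independent of $n$, $h$ and the multiplicities, such that
$$\Bigl|\,t_{\rm mix}(\varepsilon)-\log_2n-\tfrac12\log_2h_*\Bigr|\le C_\varepsilon .$$

Since $x\ge1+\log x$, we have $h-\log(n_1/n_h)\le h_*\le2h$. So $h_*$ may be replaced by $h$ if the multiplicities are equal, if $h\ge2\log n$, or if $h$ is bounded.

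The next theorem treats each starting order. Add a dummy card $D_0=0$ of a new type, with $n_0=1$, and read $D_0D_1\cdots D_n$ cyclically. Let $N_{uv}$ count the places where type $u$ is immediately followed by type $v$. Put
$$W_{uv}=N_{uv}-N_{vu},\qquad \sigma^2=\sigma(D)^2=\sum_{0\le u<v\le h}\frac{W_{uv}^2}{n_un_v}.$$
For an arrangement $x$, let $\operatorname{inv}_{uv}(x)$ count the pairs in which a card of type $v$ precedes a card of type $u$. Define the weighted inversion number
$$S(x)=\sum_{1\le u<v\le h}W_{uv}\Bigl(\frac12-\frac{\operatorname{inv}_{uv}(x)}{n_un_v}\Bigr).$$
Up to normalization, this is the first-order term in [4]. Finally, let $\Psi(t)=2\Phi\bigl(t/(4\sqrt3)\bigr)-1$, where $\Phi$ is the standard normal distribution function.

**Theorem 2 (every starting order).** Let $D$ be any deck, let $a\ge1$, and put $\eta=nh^{1/4}/a$.

1. The law of the $a$-shuffled deck is within $C\eta^2$ in total variation of the probability measure proportional to $e^{nS(x)/a}$.
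2. $\bigl|d_D(a)-\Psi(n\sigma/a)\bigr|\le C\eta$.

**Corollary 3.** If $h\to\infty$ and $\log(n_1/n_h)=o(h)$, then $d(2^k)=\Psi(n\sqrt h/2^k)+o(1)$ uniformly in $k$.

The case $h=n$ is the Bayer–Diaconis profile. For a fixed number of types the limit is different. Write $\mathcal N_{\mathbb C}(\Sigma)$ for the centred circular complex Gaussian law with covariance matrix $\Sigma$.

**Theorem 4 (a fixed number of types).** Fix $h$. Consider decks with $n_h\to\infty$, and let $n/a\to\lambda\in(0,\infty)$. Suppose that for all $r\ge1$ and $1\le u,v\le h$ the limits
$$A_r(u,v)=\lim\frac{\#\{i\le n-r:D_i=u,\ D_{i+r}=v\}}{\sqrt{n_un_v}}$$
exist, as they always do along a subsequence. Put
$$\varphi_m=\frac{\lambda}{\lambda-2\pi\mathrm im},\qquad \Sigma_m=I+\sum_{r\ge1}\bigl(\overline{\varphi_m}^{\,r}A_r+\varphi_m^rA_r^{\mathsf T}\bigr).$$
Then
$$d_D(a)\longrightarrow\Bigl\|\bigotimes_{m\ge1}\mathcal N_{\mathbb C}(\Sigma_m)-\bigotimes_{m\ge1}\mathcal N_{\mathbb C}(I)\Bigr\|_{\rm TV}.$$

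### Examples

*Alternating red and black.* Here $\Sigma_m$ has eigenvalues $1$ and $(1+\lambda^2/\pi^2m^2)^{-1}$. With independent standard exponentials $E_m$, the limit in Theorem 4 is
$$\mathbb E\Bigl(1-\frac{\sinh\lambda}{\lambda}\exp\Bigl(-\lambda^2\sum_{m\ge1}\frac{E_m}{\pi^2m^2}\Bigr)\Bigr)_+ .$$

*A fixed number $m$ of copies of each card.* As $h\to\infty$, the deck $(1,\dots,h)^m$ has $\sigma^2\sim n/m$, while the sorted deck has $\sigma^2\sim n/m^3$. Compared with distinct cards, they save $\frac12\log_2m$ and $\frac32\log_2m$ shuffles. The deck $1,\dots,h,h,\dots,1$ has $\sigma=0$, so it mixes within $\frac54\log_2n+O(1)$ shuffles.

*Blackjack.* For $1^42^4\cdots13^4$ we have $\sigma^2=5/4$. The formula of Theorem 2 is already close to the numerical estimates in [7]:

| shuffles $k$ | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|
| $\Psi(52\sigma/2^k)$ | .207 | .104 | .052 | .026 | .013 | .007 |
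| estimate in [7] | .215 | .105 | .052 | .026 | .013 | .007 |

We do not treat the dual problem of dealing distinct cards into hands. For starting orders that are already mixed when $a\ll nh^{1/4}$, our results give only an upper bound on the mixing time.

### Method

We replace the shuffle by a random walk on a circle, using a representation of descents that goes back to Stanley [14]. The second moment of the likelihood ratio is then a partition function on the union of two randomly aligned cycles. Trees contribute nothing to it, and the weighted number of cycles is $O(h)$, whatever the value of $n$.

Overlaps of two independent shuffles were used by Sellke [11]. Han and Niles-Weed [9] proved dimension-free $\chi^2$ bounds for randomly permuted independent variables. Lemma 6 below is a version of the standard polymer expansion [10], and Lemma 9 uses the size-bias concentration argument of [8, 1]. We prove both here.

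## 2. A random walk on the circle

Let $V=\{0,\dots,n\}$ and $V_u=\{i:D_i=u\}$. Let $g$ be a uniform permutation of $V$ preserving every $V_u$, and write $\mathbb E_g$ for the average over $g$. Under $\mathbb E$, the variables $(T_i)_{i\in V}$ are independent and uniform on $\mathbb R/\mathbb Z$. The ranks of the fractional parts $\{T_i-T_0\}$, $1\le i\le n$, form a uniform permutation $\pi$. We call the result of applying $\pi$ to $D$ *the word*.

Put $\psi(x)=\frac12-\{x\}$. This function is odd almost everywhere, and $\int\psi^2=1/12$. A *weighted graph* $\Gamma$ is a loopless multigraph on $V$ with oriented edges and real weights $b_e$. For $e=(i,j)$, write $\nabla_eT=T_j-T_i$, and set
$$S_\Gamma=\sum_e b_e\,\psi(\nabla_eT).$$
Terms belonging to non-parallel edges are uncorrelated.

Let $\mathcal C$ be the cycle $0\to1\to\dots\to n\to0$ with unit weights, and let $g\mathcal C$ be its image under $g$. Then
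$$w:=\sum_{e\in\mathcal C}\{\nabla_eT\}=\operatorname{des}\pi+1,\qquad S_{\mathcal C}=\frac{n-1}2-\operatorname{des}\pi.$$
Averaging over $g$ averages over all permutations that give the same word. Hence
$$S=\mathbb E_gS_{g\mathcal C}=S_{\mathcal B},\tag{2}$$
where $\mathcal B$ has an edge of weight $W_{uv}/(n_un_v)$ from each $i\in V_u$ to each $j\in V_v$, for $0\le u<v\le h$.

Row $u$ and column $u$ of $(N_{uv})$ each sum to $n_u$. Therefore $\sum_{e\ni i}|b_e|\le2$ at every vertex of $\mathcal B$, and
$$\sum_{e\in\mathcal B}b_e^2=\sigma^2\le\sum_{u\ne v}\frac{N_{uv}^2}{n_un_v}\le h+1.\tag{3}$$
Also, for each $g$,
$$12\,\mathbb E[S_{g\mathcal C}S]=\sum_{u\ne v}\frac{N_{uv}W_{uv}}{n_un_v}=\sigma^2.\tag{4}$$

Let $P_\lambda$ be the law of $T$ with density proportional to $e^{\lambda S_{\mathcal C}}$. Equivalently, the density is proportional to
$$\prod_{e\in\mathcal C}p_\lambda(\nabla_eT),\qquad p_\lambda(x)=\frac{\lambda e^{-\lambda\{x\}}}{1-e^{-\lambda}}.$$
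Note that $\int p_\lambda(x)e^{2\pi\mathrm imx}dx=\varphi_m$. We also write $P_\lambda$ for the induced law of $\pi$, which is proportional to $e^{-\lambda\operatorname{des}\pi}$. Since $\sup p_\lambda/\inf p_\lambda=e^\lambda$, we have the following fact.

**(F)** Under $P_\lambda$, the joint density of $T_1-T_0,\dots,T_n-T_{n-1}$ is within a factor $e^{\pm\lambda}$ of $p_\lambda^{\otimes n}$.

The *configuration* is the family of unordered sets $\{T_i:i\in V_u\}$, $0\le u\le h$. Its likelihood ratio under $P_\lambda$ is
$$L=\frac{\mathbb E_g\,e^{\lambda S_{g\mathcal C}}}{\mathbb E\,e^{\lambda S_{\mathcal C}}}.\tag{5}$$
This is a function of the word. Thus total variation distances among the laws $P_\lambda$ and the uniform law are the same for words as for configurations.

**Lemma 5.** Let $\lambda=n/a$, $j_*=n/(e^\lambda-1)$ and $\Omega=(w-a+j_*)/\sqrt n$. Then
$$P_\lambda(|\Omega|>t+1)\le2e^{\lambda-2t^2}\qquad(t\ge0).$$
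Moreover, $dQ_a/dP_\lambda$ is proportional to a function $R$ with values in $[0,1]$, and the following hold.

1. If $\lambda\le1$, then $\|Q_a-P_\lambda\|_{\rm TV}\le C\lambda^2$.
2. If $n\to\infty$ and $\lambda$ converges in $(0,\infty)$, then $R=e^{-(\cosh\lambda-1)\Omega^2}+o(1)$, uniformly for bounded $\Omega$.

*Proof.* The mean of $p_\lambda$ on $[0,1)$ is $(a-j_*)/n$. The tail bound follows from (F) and Hoeffding's inequality.

Put $\nu(j)=\binom{n+j}ne^{-\lambda j}$ for $j\ge0$, and $\nu(j)=0$ for $j<0$. By (1), we may take $R=\nu(j)/\max\nu$ with $j=a-w=j_*-\sqrt n\,\Omega$. We have $\nu(j)/\nu(j-1)=e^{f(j)}$, where
$$f(x)=\log(1+n/x)-\lambda,\qquad f(j_*)=0,\qquad f'(x)=-\frac n{x(x+n)}.$$
So $\nu$ is largest at $\lfloor j_*\rfloor$. Expanding $f$ at $j_*$ and summing gives part 2.

For $x\ge j_*/2$ we have $|f'(x)|\le4n/j_*^2$. Consequently
$$1-R\le\frac{4n}{j_*^2}\,(|j-j_*|+1)^2$$
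for $j\ge j_*/2$. For smaller $j$, the right side is at least $1$, so the inequality still holds. If $\lambda\le1$, its $P_\lambda$-expectation is at most $C\lambda^2$. Finally, $P_\lambda\ge(\mathbb E_{P_\lambda}R)\,Q_a$ pointwise, so $\|Q_a-P_\lambda\|_{\rm TV}\le\mathbb E_{P_\lambda}(1-R)$. ∎

## 3. An expansion in cycles

Fix $\delta=1/100$ and $r_0=\delta/16$. Put
$$\tau(z)=\int e^{z\psi}=\frac{\sinh(z/2)}{z/2},\qquad Y(\Gamma)=\sum_\gamma\prod_{e\in\gamma}\delta|b_e|.$$
The sum is over the simple cycles $\gamma$ of $\Gamma$, ignoring orientation. Two parallel edges form a cycle of length $2$.

Let $\beta(\Gamma)$ be the sum of $\pm b_eb_{e'}$ over unordered pairs of parallel edges, with the plus sign when their orientations agree. Thus $12\operatorname{Var}S_\Gamma=\sum_eb_e^2+2\beta(\Gamma)$.

**Lemma 6.** Suppose $\sum_{e\ni i}|b_e|\le6$ for every $i$. Then, for complex $|z|\le r_0$,
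$$\mathbb E\,e^{zS_\Gamma}=\exp\Bigl(\frac{z^2\beta(\Gamma)}{12}+O\bigl(|z|^4Y(\Gamma)\bigr)\Bigr)\prod_e\tau(zb_e).$$

*Proof.* Put $y_e=8|zb_e|$, so that $\sum_{e\ni i}y_e\le1/3$. For every vertex set $U$,
$$\sum_{A}\prod_{e\in A}y_e\le2^{|U|},\tag{6}$$
where $A$ ranges over edge sets all of whose components meet $U$. This is clear when $U$ is empty. Otherwise pick $i\in U$, choose the edges of $A$ at $i$, delete $i$, and add the other ends of those edges to $U$. Induction on the number of vertices of the graph gives the bound $2^{|U|-1}\prod_{e\ni i}(1+2y_e)\le2^{|U|}$.

Let $\kappa_e=e^{zb_e\psi(\nabla_eT)}/\tau(zb_e)-1$. Then $|\kappa_e|\le|zb_e|$, and $\kappa_e$ has mean zero in each of its two variables. Set
$$Z(z)=\mathbb E\prod_e(1+\kappa_e)=\sum_A\omega(A),\qquad\omega(A)=\mathbb E\prod_{e\in A}\kappa_e .$$
The weight $\omega$ is multiplicative over components. It vanishes on nonempty trees, as one sees by integrating out a leaf.

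Let $Z_U$ be the same sum restricted to edges inside $U$. For $i\in U$,
$$\frac{Z_U}{Z_{U-i}}-1=\sum_{A\ni i}\omega(A)\frac{Z_{U\setminus V(A)}}{Z_{U-i}},$$
where $A$ ranges over connected nonempty edge sets inside $U$ that touch $i$. We show by induction on $|U|$ that this quantity has modulus at most $1/2$; in particular, no $Z_U$ vanishes. The induction hypothesis bounds the last ratio by $2^{|V(A)|-1}\le2^{|A|}$, and (6) gives
$$\sum_{A\ni i}2^{|A|}|\omega(A)|\le\frac14\sum_{A\ni i}\prod_{e\in A}y_e\le\frac12 .$$

Now remove the vertices one at a time and sum the logarithms of these ratios. This defines an analytic $\log Z$ vanishing at $0$, with
$$|\log Z|\le2\sum_{A\text{ connected}}2^{|A|}|\omega(A)|.$$
Each contributing $A$ contains a cycle $\gamma$. Applying (6) with $U=V(\gamma)$ gives
$$|\log Z|\le\sum_\gamma2^{|\gamma|}\prod_{e\in\gamma}y_e\le Y(\Gamma).$$
The reflection $T\mapsto-T$ shows that $\log Z$ is even. Its quadratic coefficient is $\beta(\Gamma)/12$. By Cauchy's estimate and the maximum principle, the remainder is at most $2Y(\Gamma)(|z|/r_0)^4$. ∎

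## 4. Two randomly aligned cycles

The next estimate is where the number of types replaces the number of cards.

**Lemma 7.** Partition a finite set into $q$ classes $V_u$ of sizes $n_u$, and let $g$ be a uniform permutation preserving the classes. Suppose that weights $x_{ij}\ge0$ on ordered pairs of distinct elements satisfy, for every $u$,
$$\sum_{i\in V_u}\sum_jx_{ij}\le\frac{n_u}{25},\qquad\sum_{j\in V_u}\sum_ix_{ij}\le\frac{n_u}{25}.$$
Let $F(I)$ be the sum of $\prod x_{ij}$ over all partitions of $I$ into ordered pairs, with $F(\emptyset)=1$. Then
$$\mathbb E_g\sum_IF(I)F(gI)\le2^q .$$

*Proof.* For $s=(s_u)$, let $F_s$ be the sum of $F(I)$ over sets with $|I\cap V_u|=s_u$ for all $u$. The expectation equals
$$\sum_s\frac{F_s^2}{\prod_u\binom{n_u}{s_u}}.$$
Consider the pairings counted by $F_s$ that have $t_u$ first coordinates in $V_u$. Their total weight is at most $\prod_u(n_u/25)^{t_u}/t_u!$. Counting by second coordinates gives the same bound with $s_u-t_u$ in place of $t_u$. Take the geometric mean of the two bounds and sum over $t$. Since $\sum_t\binom st^{1/2}\le2^s$, we get
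$$F_s^2\le\prod_u\frac{(4n_u/25)^{s_u}}{s_u!}.$$
For $s\le n$ we have $s!\binom ns\ge(n!)^{s/n}\ge(n/e)^s$. The expectation is therefore at most $(1-4e/25)^{-q}\le2^q$. ∎

Unions of graphs are taken with multiplicity. Put
$$Y_g=Y(\mathcal C\cup g\mathcal C),\qquad X_g=\beta(\mathcal C\cup g\mathcal C).$$

**Lemma 8.** $\mathbb E_ge^{Y_g}\le2^{h+3}$. Hence, by Jensen's inequality, $\mathbb E_ge^{tY_g}\le e^{Cth}$ for $0\le t\le1$.

*Proof.* For $0\le t\le1$, let $\Xi_U(t)$ be the sum of $\prod_\gamma t(2\delta)^{|\gamma|}$ over families of vertex-disjoint cycles of $\mathcal C\cup g\mathcal C$ inside $U$. At most $4^\ell$ cycles of length $\ell$ pass through a vertex. So
$$\Xi_U\le\Bigl(1+\sum_{\ell\ge2}(8\delta)^\ell\Bigr)\Xi_{U-i}\le2\,\Xi_{U-i}.$$
It follows that
$$\Xi_V'(t)=\sum_\gamma(2\delta)^{|\gamma|}\,\Xi_{V\setminus V(\gamma)}(t)\ge Y_g\,\Xi_V(t),$$
and hence $e^{Y_g}\le\Xi_V(1)$.

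Write $\partial A$ for the set of odd-degree vertices of an edge set $A$. A family of disjoint cycles is determined by its edge set $A\cup gA'$, where $A,A'\subseteq\mathcal C$ and $\partial A=g\,\partial A'$. A proper subset of $\mathcal C$ is a disjoint union of directed arcs, and is determined by their ordered pairs of endpoints.

Take $x_{ij}=(2\delta)^\ell$, where $\ell$ is the length of the arc from $i$ to $j$. Then
$$\sum_{A\subseteq\mathcal C:\ \partial A=I}(2\delta)^{|A|}\le2F(I),$$
where the factor $2$ allows for $A=\mathcal C$. Thus $\Xi_V(1)\le4\sum_IF(I)F(gI)$. All row and column sums of $(x_{ij})$ are at most $2\delta/(1-2\delta)<1/25$. Apply Lemma 7 with $q=h+1$. ∎

**Lemma 9.** $\mathbb E_ge^{t(X_g-\sigma^2)}\le e^{Ct^2h}$ for $|t|\le1$.

*Proof.* We have $X_g=12\,\mathbb E[S_{\mathcal C}S_{g\mathcal C}]$, so $\mathbb E_gX_g=\sigma^2$ by (2) and (4). Write $X_g=X^+-X^-$, where $X^+$ and $X^-$ count the edges of $g\mathcal C$ that occur in $\mathcal C$ with the same and the opposite orientation.

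Let $X$ be either count, with mean $\mu$. Since $\delta^2X\le Y_g$, Lemma 8 gives $\mu\le Ch$.

The variable $X$ is a sum of indicators of events $\{g(j)=i,\ g(j+1)=i'\}$. Fix such an event of positive probability. Force its two conditions in turn, each by one transposition of values. This turns a uniform $g$ into one conditioned on the event. It changes $g$ at no more than four points, and so changes $X$ by at most $8$.

Summing over the events, we see that $M(t)=\mathbb E_ge^{tX}$ satisfies
$$\mu e^{-8|t|}\le M'(t)/M(t)\le\mu e^{8|t|}.$$
Thus $|\log M(t)-\mu t|\le Cht^2$ for $|t|\le2$. Combine the bounds for $X^+$ and $X^-$ by Cauchy–Schwarz. ∎

## 5. Proofs of Theorem 2 and Corollary 3

Put $\lambda=n/a$, so that $\eta^4=\lambda^4h$. We may assume that $\eta$, and hence $\lambda$, is smaller than a suitable absolute constant, since otherwise the theorem is trivial.

Let $\Gamma_g=\mathcal C\cup g\mathcal C\cup(-\mathcal B)$, where $-\mathcal B$ is $\mathcal B$ with its weights negated. It satisfies the hypothesis of Lemma 6. By (4), $\beta(\Gamma_g)=X_g-2\sigma^2$.

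Let $M$ and $M_g$ be the symmetric adjacency matrices of $\mathcal B$ and $\Gamma_g$, formed with the weights $|b_e|$. Their operator norms are at most $2$ and $6$. The matrix $M$ is constant on each block $V_u\times V_v$, so its rank is at most $h+1$. The cycles of length $\ell$ that use an edge of $\mathcal B$ therefore contribute at most
$$\delta^\ell\operatorname{tr}(MM_g^{\ell-1})\le(h+1)(6\delta)^\ell$$
to $Y(\Gamma_g)$. Consequently $Y(\mathcal B)\le Ch$ and $Y(\Gamma_g)\le Y_g+Ch$.

Using Lemma 6, (3), and $\log\tau(z)=z^2/24+O(|z|^4)$, we obtain
$$\mathbb E\,e^{zS}=\exp\bigl(z^2\sigma^2/24+O(|z|^4h)\bigr)\qquad(|z|\le r_0),\tag{7}$$
$$\mathbb E\,e^{\lambda S_{\mathcal C}}=\tau(\lambda)^{n+1}e^{O(\lambda^4)},$$
$$\mathbb E\,e^{\lambda S_{\Gamma_g}}=\tau(\lambda)^{2n+2}\exp\Bigl(\frac{\lambda^2\sigma^2}{24}+\frac{\lambda^2(X_g-2\sigma^2)}{12}+O\bigl(\lambda^4(h+Y_g)\bigr)\Bigr).$$

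**Part 1.** Let $\widetilde L=e^{\lambda S}/\mathbb Ee^{\lambda S}$. Squaring (5) introduces two independent permutations. Since $S$ is invariant under both, we may take one to be the identity. Hence
$$\mathbb E\frac{L^2}{\widetilde L}
=\frac{\mathbb Ee^{\lambda S}\cdot\mathbb E_g\mathbb E\,e^{\lambda S_{\Gamma_g}}}{(\mathbb Ee^{\lambda S_{\mathcal C}})^2}
\le e^{C\eta^4}\,\mathbb E_g\exp\Bigl(\frac{\lambda^2}{12}(X_g-\sigma^2)+C\lambda^4Y_g\Bigr).$$
By Cauchy–Schwarz and Lemmas 8 and 9, this is at most $e^{C\eta^4}$. Therefore
$$\mathbb E|L-\widetilde L|\le\bigl(\mathbb E[L^2/\widetilde L]-1\bigr)^{1/2}\le C\eta^2.$$
Together with Lemma 5, this proves part 1.

**Part 2.** Put $s=\lambda\sigma/\sqrt{12}$ and $f(x)=(1-e^x)_+$. The function $f$ is $1$-Lipschitz. By part 1 and (7),
$$d_D(a)=\mathbb E(1-\widetilde L)_++O(\eta^2)=\mathbb Ef(\lambda S-s^2/2)+O(\eta^2).$$
For every real $t$,
$$\bigl|\mathbb Ee^{\mathrm it\lambda S}-e^{-t^2s^2/2}\bigr|\le C\min(1,t^4\eta^4).$$
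Indeed, this follows from (7) when $|t|\eta\le r_0$, and is trivial otherwise.

The Fourier transform of $f'$ has modulus $(1+t^2)^{-1/2}\le1/|t|$. Let $N$ be standard normal. Integrating $f'$ against the difference of the two distribution functions and using Parseval's identity gives
$$\bigl|\mathbb Ef(\lambda S-s^2/2)-\mathbb Ef(sN-s^2/2)\bigr|\le C\int_{\mathbb R}\frac{\min(1,t^4\eta^4)}{t^2}\,dt\le C\eta .$$
Finally, $\mathbb Ef(sN-s^2/2)=2\Phi(s/2)-1=\Psi(n\sigma/a)$. ∎

**Proof of Corollary 3.** For $r\ge3$, define the *cyclic block* on types $u+1,\dots,u+r$ as follows. Start with $(u+1,\dots,u+r)^{n_{u+r}}$, and insert each remaining card of these types next to a card of its own type. In any deck containing this block,
$$W_{v-1,v}=n_{u+r}\qquad(u+2\le v\le u+r).\tag{8}$$
The block contributes at least $(r-1)(n_{u+r}/n_{u+1})^2$ to $\sigma^2$. Concatenate $\lfloor h/r\rfloor$ such blocks and use $x^2\ge1+2\log x$. This gives a deck with
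$$\sigma^2\ge(r-1)\bigl(\lfloor h/r\rfloor-2\log(n_1/n_h)\bigr).$$
Since $r$ is arbitrary, this and (3) give $\max_D\sigma^2\sim h$. Theorem 2 proves the corollary uniformly over those $k$ with $n\sqrt h/2^k\le h^{1/8}$. For smaller $k$, both sides tend to $1$, because $d(2^k)$ is nonincreasing in $k$. ∎

## 6. Proof of Theorem 4

Now $\lambda$ need not be small, so Lemma 6 does not apply. Instead we split the walk into independent clusters and apply Lemma 7 to a small fraction of them at a time. In this section constants may depend on $h$ and $\lambda$. Steps 1–3 concern $P_{\lambda_n}$ for an arbitrary sequence $\lambda_n\to\lambda$.

### Step 1. Independent clusters

There are constants $\alpha\in(0,1)$ and $K\ge1$ such that
$$p_{\lambda_n}=\alpha+(1-\alpha)\rho,$$
where $\rho$ is a probability density on the circle whose supremum and variation are at most $K$.

Expand $\prod_ep_{\lambda_n}(\nabla_eT)$ accordingly. Each edge of $\mathcal C$ is *open* independently with probability $1-\alpha$, and each open edge carries a factor $\rho$. The term with all edges open has mass at most $K(1-\alpha)^{n+1}$. In every other term the open clusters are arcs, which carry independent walks with step density $\rho$ and uniform starting points.

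Define the *load* of a cluster $\Lambda$ to be $\sum_{i\in\Lambda\setminus\{0\}}|\Lambda|/n_{D_i}$. Cluster sizes have geometric tails. So the sum of the loads has bounded expectation and, by Cauchy–Schwarz, the sum of their squares has expectation $O(1/n_h)$. Each card is a singleton cluster with probability $\alpha^2$, and these events are independent for nonadjacent cards.

Given $\varepsilon>0$, the following therefore hold with probability at least $1-\varepsilon$ for large $n$:

- (a) There are at least $M_u=\lceil\alpha^2n_u/2\rceil$ singletons of each type $u\ge1$.
- (b) The total load and the size of the cluster of $0$ are at most $C_\varepsilon$.
- (c) Every load is at most $n_h^{-1/4}$.

Add a point with density at most $K$ to $M$ independent uniform points. The resulting unordered set is within $\sqrt{K/M}$ in total variation of $M+1$ uniform points. Indeed, its likelihood ratio is an average of $M+1$ independent variables with mean $1$ and variance at most $K$.

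By (a) and (b), we may therefore close the edges in the cluster of $0$ one at a time, working inward from its ends, at total cost $o(1)$. After this, $T_0$ is independent and uniform, and we discard it. Let $\mu$ be the resulting configuration law, averaged over the open edges. Let $\mu_0$ be the configuration law of independent uniform points. The distance of the $P_{\lambda_n}$-word from uniform is $\|\mu-\mu_0\|_{\rm TV}+o(1)$.

### Step 2. Only the counts in small arcs matter

Divide the circle into $B$ equal arcs. Let $\Pi_B$ resample every point uniformly within its arc. We claim that
$$\lim_{B\to\infty}\limsup_{n\to\infty}\|\mu-\Pi_B\mu\|_{\rm TV}=0.\tag{9}$$

Condition on open edges satisfying (a)–(c). Split the non-singleton clusters greedily into $O_\varepsilon(1)$ groups, each of total load at most $\alpha^2/(200K^2)$. Resample the groups one at a time. Different clusters are independent, and resampling does not change the law of the singletons. It is therefore enough to bound the distance by $CB^{-1/2}$ for one group together with all the singletons.

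Let $f$ be the joint density of these points. Let $g$ be a uniform type-preserving permutation of the corresponding cards, and let $f_g$ be the permuted density. The configuration has likelihood ratio $\bar f=\mathbb E_gf_g$.

Let $\mathcal H$ be convolution with independent $N(0,B^{-2})$ noise in every coordinate. Its Fourier multiplier at an integer vector $m$ is $e^{-2\pi^2|m|^2/B^2}$. Apply the Poincaré inequality on cubes of side $1/B$ to the part of $\bar f$ with $|m|\le B$, and the contractivity of $I-\Pi_B$ to the rest. With constants independent of the dimension, this gives
$$\|\bar f-\Pi_B\bar f\|_2^2\le C\sum_m\min\Bigl(1,\frac{|m|^2}{B^2}\Bigr)\bigl|\widehat{\bar f}(m)\bigr|^2\le C\,\mathbb E_g\langle f,(I-\mathcal H)f_g\rangle.\tag{10}$$

Fix $g$. Form a bipartite multigraph whose vertices are the clusters of $f$ and the clusters of $f_g$, including singletons. Each card is an edge joining the two clusters that contain it. Let $U$ be the set of cards that are not bridges of this graph.

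Each cluster has a rotation-invariant law. So a frequency $m$ contributes to $\langle f,(I-\mathcal H)f_g\rangle$ only if it sums to zero on every cluster of both families. Such an $m$ is a circulation, and hence vanishes on bridges. We may thus replace $f$ and $f_g$ by their marginals $f^U$ and $f_g^U$ on the coordinates in $U$.

These marginals are products of convolution powers of $\rho$ along disjoint paths. They are bounded by $K^{|U|}$. Translating one coordinate by $x$ changes them by at most $2K|x|$ in $L^1$. Hence
$$|\langle f,(I-\mathcal H)f_g\rangle|\le\frac{2K}B\,|U|K^{|U|}.\tag{11}$$

A uniformly chosen subgraph with all degrees even contains each non-bridge with probability $1/2$. So some set $I$ of at least $|U|/2$ cards meets every cluster of both families in an even number of cards.

In Lemma 7, take $x_{ij}=4K^2$ for distinct cards in the same cluster of $f$, and $x_{ij}=0$ otherwise. The hypotheses hold by (a) and the bound on the load of the group. The set $I$ can be paired off within the clusters of either family, so
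$$|U|K^{|U|}\le(2K)^{2|I|}\le\sum_JF(J)F(gJ).$$
By Lemma 7, the right side has expectation at most $2^h$. Now (10) and (11) give $\|\bar f-\Pi_B\bar f\|_2^2\le C/B$.

Averaging over the open edges, the upper limit in (9) is at most $\varepsilon+C_\varepsilon B^{-1/2}$. This proves (9).

### Step 3. The limit of the counts

For a mean-zero function $\chi$ that is constant on the $B$ arcs, put
$$\xi_u(\chi)=n_u^{-1/2}\sum_{i\in V_u}\chi(T_i).$$
Given the open edges, these variables are sums of independent centred contributions from the clusters. By (c), the contributions are uniformly small.

Fix $r$, and count the pairs $(i,i+r)$ of types $(u,v)$ that lie in one cluster. By Chebyshev's inequality, this count divided by $\sqrt{n_un_v}$ tends in probability to $(1-\alpha)^rA_r(u,v)$. Its expectation is at most $(1-\alpha)^r$, so large $r$ are uniformly negligible. Also $(1-\alpha)\hat\rho(m)=\hat p_{\lambda_n}(m)$ for $m\ne0$.

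The conditional covariances therefore converge in probability to those of the real Gaussian field whose Fourier coefficients $(\xi_u(e^{2\pi\mathrm imx}))_{u}$, $m\ge1$, are independent with laws $\mathcal N_{\mathbb C}(\Sigma_m)$. Lindeberg's theorem gives weak convergence of the normalized arc counts.

This convergence also holds in total variation once each lattice point is spread uniformly over its cell. To see this, note that (a) holds with probability tending to one. On that event, the counts are the sum of two independent vectors: the multinomial counts of $M_u$ singletons of each type, and a remainder that is tight after normalization. By the local limit theorem, the first vector, spread over cells, converges in total variation to a nondegenerate Gaussian on the space of vectors with sum zero in each type. Convolution with this Gaussian turns weak subsequential convergence of the remainder into convergence in total variation.

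The same applies to $\mu_0$, with $\Sigma_m=I$. Thus $\|\Pi_B\mu-\mu_0\|_{\rm TV}$ converges to the distance between the two Gaussian fields observed on the $B$ arcs.

Let $B\to\infty$ through powers of $2$. The $\Sigma_m$ are uniformly bounded, since $\|A_r\|\le1$ and $|\varphi_m|\le|\varphi_1|<1$. So the dyadic arcs determine the field under both laws. By martingale convergence, these distances tend to the distance in Theorem 4.

With (9), this proves the theorem for $P_{\lambda_n}$ in place of $Q_a$. The limiting counts do not depend on the sequence $\lambda_n$, so we have also proved:

**(S)** If $\lambda_n,\lambda_n'\to\lambda$, the word laws under $P_{\lambda_n}$ and $P_{\lambda_n'}$ are at total variation distance $o(1)$.

### Step 4. Return to the $a$-shuffle

Take $\lambda_n=n/a$ and $P=P_{\lambda_n}$, with $\Omega$ and $R$ as in Lemma 5. Let $E_n$ be any events determined by the word. Tilting $P$ by $e^{-t\Omega}$ gives $P_{\lambda_n+t/\sqrt n}$. By (S) and the tail bound on $\Omega$,
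$$\mathbb E_P\bigl[e^{-t\Omega}(\mathbf 1_{E_n}-P(E_n))\bigr]\to0\qquad\text{for every }t\in\mathbb R.$$
The measures $P(\Omega\in\cdot\,,E_n)$ and $P(\Omega\in\cdot)P(E_n)$ have uniformly Gaussian tails. Along any subsequence where both converge weakly, their limits have the same Laplace transform, and so are equal.

Part 2 of Lemma 5 now gives $\mathbb E_P[R(\mathbf 1_{E_n}-P(E_n))]\to0$. It also shows that $\mathbb E_PR$ is bounded away from zero. Hence $Q_a(E_n)-P(E_n)\to0$. Since the events $E_n$ were arbitrary, the theorem follows. ∎

## 7. Proof of Theorem 1

**Upper bound.** The dummy card contributes at most $2$ to $\sigma^2$. For $1\le u<v$ we have $|W_{uv}|/n_u\le n_v/n_{v-1}$, and $\sum_u|W_{uv}|\le2n_v$. Hence $\sigma^2\le2H+2$ for every deck. Since $\Psi(t)\le t$, Theorem 2 gives $d(a)\le Cn\sqrt{h_*}/a$.

**Lower bound.** It suffices to show that $d(a)\to1$ along any sequence with $a=2^k$ and $n\sqrt{h_*}/a\to\infty$. We may pass to subsequences. We may also increase $k$, because $d(2^k)$ is nonincreasing in $k$. There are three cases.

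*Case 1: $H/\sqrt h\to\infty$.* By (8), the cyclic block on types $v-2,v-1,v$ contributes at least $n_v/n_{v-1}$ to $\sigma^2$. Use these blocks for all $v\ge3$ in the best residue class modulo $3$. This gives a deck with $\sigma^2\ge(H-1)/3\sim h_*/3$.

Fix $M$, and increase $k$ until $n\sqrt{h_*}/a\in[M,2M)$. Then $\eta\to0$, and Theorem 2 gives $\liminf d(a)\ge\Psi(M/\sqrt3)$. Let $M\to\infty$.

*Case 2: $h\to\infty$ and $H=O(\sqrt h)$.* Put $\lambda=n/a$. After increasing $k$, we may assume that $\lambda\to0$ and $\lambda^4h\to\infty$. Choose a deck containing the segment $(u-1,u)^{n_u}$ for every even $u$. Set
$$\xi_u=n_u^{-1/2}\sum_{i\in V_u}e^{2\pi\mathrm iT_i},\qquad\Theta=\sum_{u\ge2\text{ even}}(|\xi_u|^2-1).$$
The statistic $\Theta$ is a function of the configuration. By Lemma 5, (F) and the remark after (5), it suffices to show that $\Theta$ distinguishes independent $p_\lambda$ increments from independent uniform increments.

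Under either law the summands of $\Theta$ are independent, since they depend on disjoint sets of increments. Let $\varphi$ be the mean of $e^{2\pi\mathrm ix}$ for one increment $x$. Thus $\varphi=0$ in the uniform case, and $\varphi=\lambda/(\lambda-2\pi\mathrm i)$ in the other.

In the expansion of $\mathbb E|\xi_u|^4$, a term with sorted indices $i_1\le i_2\le i_3\le i_4$ has modulus at most $n_u^{-2}|\varphi|^{(i_2-i_1)+(i_4-i_3)}$. So $\mathbb E|\xi_u|^4\le C$, and $\operatorname{Var}\Theta\le Ch$ under both laws. Moreover,
$$\mathbb E|\xi_u|^2-1=2\sum_{r=1}^{n_u-1}\Bigl(1-\frac r{n_u}\Bigr)\operatorname{Re}\varphi^{2r}.$$
This is zero in the uniform case. In the other case $\varphi^2=-\lambda^2/(4\pi^2)+O(\lambda^3)$, so it is at most $-c\lambda^2$ whenever $n_u\ge2$.

At most $H+1=o(h)$ types have $n_u=1$. The two means of $\Theta$ therefore differ by at least $c\lambda^2h$, which is much larger than $\sqrt h$. Chebyshev's inequality gives $d(a)\to1$.

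*Case 3: $h$ is bounded.* Now $n/a\to\infty$. Merging types cannot increase total variation distance, so we may merge types $1,\dots,h-1$ and assume $h=2$.

Suppose first that $n_2\to\infty$. Use the deck $(1,2)^{n_2}1^{n_1-n_2}$. Given $M$, increase $k$ and pass to a subsequence so that Theorem 4 applies with $\lambda\in[M,2M]$. Here $A_r(2,2)$ is $1$ for even $r$ and $0$ for odd $r$. Thus, for $m\le M/\pi$,
$$\Sigma_m(2,2)=1+2\operatorname{Re}\frac{\varphi_m^2}{1-\varphi_m^2}=1-\frac{\lambda^2}{2(\lambda^2+\pi^2m^2)}\le\frac34 .$$
Apply Chebyshev's inequality to the sum of the squared moduli of these coordinates. It shows that the limiting distance is at least $1-C/M$. Let $M\to\infty$.

Suppose instead that $n_2$ is bounded, and put a card of type $2$ on top. An $a$-shuffle can be generated by giving the final positions independent uniform labels in $\{1,\dots,a\}$. The cards are then placed in order into the positions labelled $1$, next into those labelled $2$, and so on [3].

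Let $t=\lceil\sqrt{an}\rceil$. The top card lands in the first $t$ positions with probability at least $1-(1-1/a)^t\to1$. Under the uniform law, these positions contain a card of type $2$ with probability at most $n_2t/n\to0$. So again $d(a)\to1$. ∎

**Remark.** The scale $nh^{1/4}$ in Theorem 2 cannot be lowered in general. For even $h$, the deck $(1,2)^h(3,4)^h\cdots(h-1,h)^h$ has bounded $\sigma$. Yet the argument of Case 2 shows that $d_D(a)\to1$ when $n\ll a\ll nh^{1/4}$.

## References

1. R. Arratia and P. Baxendale, Bounded size bias coupling: a Gamma function bound, and universal Dickman-function behavior, *Probab. Theory Related Fields* 162 (2015).
2. S. Assaf, P. Diaconis and K. Soundararajan, A rule of thumb for riffle shuffling, *Ann. Appl. Probab.* 21 (2011), 843–875.
3. D. Bayer and P. Diaconis, Trailing the dovetail shuffle to its lair, *Ann. Appl. Probab.* 2 (1992), 294–313.
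4. M. Conger and J. Howald, A better way to deal the cards, *Amer. Math. Monthly* 117 (2010); arXiv:0901.1324.
5. M. Conger and D. Viswanath, Riffle shuffles of decks with repeated cards, *Ann. Probab.* 34 (2006), 804–819.
6. M. Conger and D. Viswanath, Normal approximations for descents and inversions of permutations of multisets, *J. Theoret. Probab.* 20 (2007), 309–325.
7. M. Conger and D. Viswanath, Shuffling cards for blackjack, bridge, and other card games, arXiv:math/0606031.
8. S. Ghosh and L. Goldstein, Concentration of measures via size-biased couplings, *Probab. Theory Related Fields* 149 (2011).
9. Y. Han and J. Niles-Weed, Approximate independence of permutation mixtures, arXiv:2408.09341.
10. R. Kotecký and D. Preiss, Cluster expansion for abstract polymer models, *Comm. Math. Phys.* 103 (1986).
11. M. Sellke, Cutoff for the asymmetric riffle shuffle, *Ann. Probab.* 50 (2022).
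12. M. Sellke, J. Shi and J. Wang, Universality of cutoff for riffle shuffling, arXiv:2510.22783.
13. J. Shen, The cutoff profile for random transpositions on repeated cards in the full range of parameters, arXiv:2604.23890.
14. R. Stanley, Eulerian partitions of a unit hypercube, in *Higher Combinatorics*, Reidel, 1977.
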